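\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bcal}{\mathcal B}
\newcommand{\ccal}{\mathcal C}
\newcommand{\ecal}{\mathcal E}
\newcommand{\ucal}{\mathcal U}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Two nodal domains for locally generic metrics]{Eigenfunctions with two nodal domains for locally generic metrics on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of nodal domains of Laplace eigenfunctions need not tend to infinity for generic metrics. On every closed connected manifold of dimension at least three there is a $C^\infty$-open, $C^0$-dense set of metrics in which a generic metric has infinitely many eigenfunctions with exactly two nodal domains.

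The same conclusion holds near every flat torus, including in dimension two.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the smallest number of nodal domains that can occur at high energy. Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension $n$, and let $u_j$ be an orthonormal basis of real eigenfunctions,
\[
\Delta_g u_j=-E_ju_j,\qquad E_j\to\infty .
\]
Write $N(u)$ for the number of components of $\{u\neq0\}$. Stern \cite{St} and Lewy \cite{Le} found sequences with $N(u_j)=2$ on the square and on the round $S^2$. Jung and Zelditch \cite{JZ} found them on circle bundles with generic invariant metrics. These constructions depend on symmetry or on multiple eigenvalues, and they leave two questions open.
\begin{itemize}
\item[(a)] Does $N(u_j)\to\infty$ for a generic metric?
\item[(b)] Which manifolds carry a metric with $\liminf N(u_j)<\infty$?
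\end{itemize}
Our main result (Theorem \ref{MAIN}) answers both when $n\geq3$: the answer to (a) is negative on every manifold, so the answer to (b) is all of them. Theorem \ref{CONST} shows that (a) also has a negative answer on the two-torus.

\subsection{Admissible metrics}
Throughout, $\langle\cdot,\cdot\rangle$ is the complex bilinear extension of $g$. For a real function $\phi$ and a unit vector $e\perp\nabla\phi$, put
\[
\bcal_\phi(e)=(1+|\nabla\phi|^2)\,\nabla^2\phi(e,e)+\nabla^2\phi(\nabla\phi,\nabla\phi).
\]
We call $\phi$ \emph{admissible} at a point if there $\nabla\phi\neq0$ and $\bcal_\phi(e)>0$ for some such $e$. In Section \ref{STABLE} we define stable closed geodesics, and attach to each a positive quadratic form $Q$ in the normal variable $y$.

\begin{defi}\label{ADM}
A metric is \emph{admissible} if it has a stable simple closed geodesic $\gamma$, and there are $\phi_1,\phi_2\in C^\infty(M)$ and closed sets $X,K_1,K_2$, with $X\cap\gamma=\emptyset$, such that for $i=1,2$:
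\begin{itemize}
\item[(i)] $\phi_1=\phi_2$ outside $X$, and $\phi_1=-\frac12Q+O(|y|^3)$ near $\gamma$;
\item[(ii)] $\phi_i$ is admissible on $K_i\setminus\gamma$;
\item[(iii)] $\phi_i<\phi_{3-i}$ on the closure of $M\setminus K_i$;
\item[(iv)] $|\nabla\phi_i|>2$ on $K_i\cap X$.
\end{itemize}
The set of admissible metrics is denoted by $\ucal(M)$.
\end{defi}

\subsection{Statement of results}
Spaces of metrics carry the $C^\infty$ topology unless we say otherwise, and \emph{generic} refers to a residual subset.

\begin{theo}\label{MAIN}
Let $M$ be a closed connected manifold of dimension $n\geq3$.
\begin{enumerate}
\item $\ucal(M)$ is open, and it is dense among all metrics in the $C^0$ topology.
\item A generic $g\in\ucal(M)$ has simple spectrum, and infinitely many of its eigenfunctions have zero as a regular value and exactly two nodal domains.
\end{enumerate}
\end{theo}

\begin{theo}\label{CONST}
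Conclusion (2) also holds for generic metrics in a neighborhood of any flat metric on $\T^n$, $n\geq2$. For $n\geq3$, the round metric lies in the $C^\infty$ closure of $\ucal(S^n)$.
\end{theo}

The closest earlier results are \cite{JZ} and its extension to free torus actions by Cianci, Judge, Lin and Sutton \cite{CJLS}. There, genericity is taken among invariant metrics, and most manifolds admit no such action. On an arbitrary manifold, Enciso and Peralta-Salas \cite{EP} prescribe nodal sets at the bottom of the spectrum. We know of no earlier example with simple spectrum and $\liminf N(u_j)<\infty$.

Question (a) has a counterpart for critical points, which goes back to Yau and was raised for generic metrics by Jakobson and Nadirashvili \cite{JN}. Gu and Yau \cite{GY} recently proved that on a generic closed orientable surface the number of critical points does tend to infinity. By Theorem \ref{CONST}, the two counts behave differently already on $\T^2$.

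\begin{rema}
Our subsequences may be very sparse. We do not decide the conjecture of Hoffmann-Ostenhof, recorded in \cite{JZ16}, that $\limsup N(u_j)=\infty$ for some eigenbasis of every manifold. Nor is $\ucal(M)$ always dense in $C^\infty$, since it contains no negatively curved metric.
\end{rema}

\subsection{Outline of the proof}
We construct quasimodes whose error is small compared with their local size.

\begin{defi}\label{QDEF}
A metric has \emph{two-domain quasimodes} if for every $J$ there is a sequence $\lambda\to\infty$, with real numbers $E=\lambda^2+O(\lambda)$, smooth real functions $u$ and positive functions $W$, such that $N(u)=2$ and, pointwise on $M$,
\begin{gather}
|\nabla^ju|\leq C_{j,J}\lambda^{j+1}W,\qquad |\nabla^j(\Delta+E)u|\leq C_{j,J}\lambda^{j+1-J}W\qquad(j\geq0),\label{Q1}\\
|u|+\lambda^{-1}|\nabla u|\geq\lambda^{-4n}W.\label{Q2}
\end{gather}
\end{defi}

\begin{prop}\label{QUASI}
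For $n\geq3$, the metrics with two-domain quasimodes are dense in $\ucal(M)$.
\end{prop}

\begin{prop}\label{GENERIC}
Let $n\geq2$. If the metrics with two-domain quasimodes are dense in an open set of metrics, then conclusion (2) of Theorem \ref{MAIN} holds generically in that set.
\end{prop}

The count of nodal domains follows the two steps of \cite{JZ}. Jung and Zelditch first show that every nodal domain of $\Re(fe^{im\theta})$ meets one fixed circle fiber. They then observe that the nodal set near a regular zero of $f$ is a helicoid, which joins each positive arc of the fiber to the next one.

For us the fiber is replaced by $\gamma$, which carries a Gaussian beam. Away from $\gamma$, the equation $\partial_\theta=im$ is replaced by an approximate first order equation along $\nabla\phi_i$. It forces every nodal domain to reach $\gamma$ (Section \ref{MAXSECT}). We then join the arcs of $\gamma$ by helicoids, produced by interference between the beam and a few wave packets (Section \ref{HELSECT}).

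The other tools also have precedents. The beam is classical \cite{Ra}, and $\bcal_\phi>0$ is H\"ormander's bracket condition \cite{Ho}. The use of two weights comes from Burq \cite{Bu}. Speeding up decay by oscillating coefficients goes back to Pli\'s \cite{Pl}. As far as we know, the scheme of adding random packets under an exponential weight and then correcting the metric originates in the counterexamples \cite{OAI} to Yau's upper bound on nodal measure. We prove all that we need of it.

\section{Geometric background}

Until Section \ref{PERT} we assume $n\geq3$.

\subsection{Stable geodesics}\label{STABLE}
Let $\gamma$ be a simple closed geodesic of length $\ell$, with Fermi coordinates $(s,y)$. The Poincar\'e map $Y\mapsto Y(\cdot+\ell)$ acts on complex normal Jacobi fields and preserves the Hermitian form $\Im\langle Y',\overline Y\rangle$. We call $\gamma$ \emph{stable} if the spectrum of this map is a disjoint union $S\cup\overline S$ and the form is positive definite on the spectral subspace of $S$. This condition persists under perturbation of $g$, and the geodesic and the subspace vary continuously.

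The subspace has a basis of eigenvectors $Y_1,\dots,Y_{n-1}$ with eigenvalues $e^{i\alpha_j}$, $\alpha_j\in\R$. It is Lagrangian, since no product of two of these eigenvalues is $1$. So the matrix $Y=(Y_j)$ is invertible, and $\Gamma=Y'Y^{-1}$ is a symmetric periodic solution of the Riccati equation with $\Im\Gamma>0$. Put
\[
\Phi_2=i\big(s+\tfrac12\langle\Gamma y,y\rangle\big),\qquad Q=-\Re\Phi_2 .
\]
The Riccati equation says that $\langle\nabla\Phi_2,\nabla\Phi_2\rangle=-1+O(|y|^3)$.

More generally, suppose $\Phi=\phi_0+i\psi=\Phi_2+O(|y|^3)$ is smooth and $\langle\nabla\Phi,\nabla\Phi\rangle=-1+O(|y|^m)$. Set $H=-\nabla^2\phi_0(\nabla\phi_0,\nabla\phi_0)$. Then
\[
|\nabla\phi_0|\asymp|y|,\qquad H\asymp|y|^2,\qquad \nabla^2\phi_0(\nabla\psi,\cdot)=O(|y|),
\]
and modulo $O(|y|^m)$,
\begin{equation}\label{EIK}
|\nabla\psi|^2=1+|\nabla\phi_0|^2,\qquad\langle\nabla\psi,\nabla\phi_0\rangle=0,\qquad\nabla^2\phi_0(\nabla\psi,\nabla\psi)=H .
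\end{equation}
For the last identity, differentiate the eikonal equation along $\overline{\nabla\Phi}$, which is tangent to $\gamma$, and take the real part.

\begin{lemm}\label{NEAR}
Let $\phi=-\frac12Q+h$, where $|\partial_s^a\partial_y^\nu h|\leq C_0|y|^{3-|\nu|}$ for $a+|\nu|\leq2$. Then $\phi$ is admissible for $0<|y|<r$. The radius $r$ depends only on $C_0$, a lower bound for $\Im\Gamma$, and bounds for finitely many derivatives of $g$ and $\Gamma$.
\end{lemm}

\begin{proof}
Use \eqref{EIK} with $\Phi=\Phi_2$ and $m=3$. We have $|\nabla\phi|\asymp|y|$ and $\langle\nabla\phi,\nabla\psi\rangle=O(|y|^3)$. Hence the normalized projection of $\nabla\psi$ to $\nabla\phi^\perp$ is $e=\nabla\psi+O(|y|^2)$. Since $\nabla\psi=\partial_s+O(|y|)$ and the Christoffel symbols vanish on $\gamma$, we have $\nabla^2h(\nabla\psi,\nabla\psi)=O(|y|^3)$. Therefore $\bcal_\phi(e)=\frac12H-\frac18H+O(|y|^3)>0$.
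\end{proof}

\subsection{Proof of Theorem \ref{MAIN}(1)}\label{OPEN}
Let $g'$ be close to $g\in\ucal(M)$. After a diffeomorphism close to the identity, $\gamma$ is a stable geodesic of $g'$, and its form $Q'$ is close to $Q$. Add $\frac12(Q-Q')$, times a fixed cutoff, to both weights. They are admissible in a fixed punctured neighborhood of $\gamma$ by Lemma \ref{NEAR}. The remaining conditions are strict inequalities on compact sets. So $\ucal(M)$ is open.

For density, start from any metric and an embedded loop with trivial normal bundle. After a $C^0$-small change in a thin tube, the metric is $ds^2+dr^2+r^2d\omega^2$ for $r=|y|\leq4r_0$. Let $X$ be the complement of $\{r<3r_0\}$.

\emph{Outside the tube.} The complement of $\{r<2r_0\}$ is connected. It therefore has a Morse function $f_1$ with no interior local maximum, equal to $-r$ for $2r_0\leq r\leq4r_0$ \cite[Theorem 8.1]{Mi}. Near each critical point $x$ choose a regular point $x'$ with $f_1(x')>f_1(x)$. Let $f_2$ be $f_1$ composed with a diffeomorphism, supported in small balls in $X$, which exchanges each $x$ with $x'$.

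Then $f_i<f_{3-i}$ at the critical points of $f_i$. Let $K_i$ be the complement in $M$ of small open balls about them. Put $h_i=e^{Cf_i}$ and $\phi_i=C'h_i$. For a unit vector $e\perp\nabla f_i$,
\[
\bcal_{\phi_i}(e)=(C'Ch_i)^3\Big(C|\nabla f_i|^4+|\nabla f_i|^2\nabla^2f_i(e,e)+\nabla^2f_i(\nabla f_i,\nabla f_i)\Big)+O_C(C').
\]
Taking first $C$ and then $C'$ large gives (ii)--(iv) outside $\{r<2r_0\}$.

\emph{Inside the tube.} Consider a metric $A(r)^2ds^2+dr^2+B(r)^2d\omega^2$ and a radial function $\phi$ with $\phi'<0$. Put $F=\frac12\log(1+\phi'^2)$. Testing $\bcal_\phi$ in the $s$ direction and in an $\omega$ direction shows that $\phi$ is admissible wherever
\begin{equation}\label{RADIAL}
F'<\mu:=\max(-A'/A,\,-B'/B).
\end{equation}
Take $A=e^a$ and $B=re^b$, where $|a|,|b|\leq\epsilon$ and $a=b=0$ for $r\geq2r_0$. Let $a$ be a smoothed sawtooth, equal to $a(0)-\kappa^2r^2/2$ near $0$. We require $a'<0$ on $(0,2r_0)$, except on finitely many very short closed intervals in $(r_0,2r_0)$. Let $b$ be supported near those intervals, with $b'<-1/r$ on them. Then $\mu>0$ on $(0,2r_0)$, and with enough teeth $\int_0^{2r_0}\mu$ is as large as we please.

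The core $\gamma$ is a geodesic with Jacobi equation $Y''=-\kappa^2Y$. We choose $\kappa>0$ with $\kappa\ell\notin\pi\Z$, so that $\gamma$ is stable and $Q=\kappa r^2/2$. The function $-\kappa r^2/4$ satisfies \eqref{RADIAL} near $0$, and $C'e^{-Cr}$ satisfies it near $2r_0$. Since $\mu>0$ has a large integral, the two corresponding functions $F$ can be joined by a positive solution of \eqref{RADIAL}. This determines $\phi'$. We set $\phi_1=\phi_2=\phi$ in the tube and add a constant to the weights outside. The new metric is admissible, and is $C^0$-close to the original one for small $\epsilon$. \qed

\section{Local quasimodes}

By the theorem of Klingenberg and Takens \cite{KT}, a $C^\infty$-small perturbation puts the Poincar\'e map of a closed geodesic in any given open dense conjugation invariant set. By Baire's theorem, the metrics in $\ucal(M)$ for which
\begin{equation}\label{NONRES}
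\nu\cdot\alpha\notin2\pi\Z\qquad\text{for all multi-indices }\nu\neq0
\end{equation}
are therefore dense. We fix such a metric and an integer $J\geq5n$, and construct the quasimodes of Definition \ref{QDEF}.

Let $\lambda\in\frac{2\pi}{\ell}\Z$ be large and positive, and set
\[
\rho=\lambda^{-\delta},\quad\delta=10^{-4}n^{-2},\qquad R=\lambda^{-1/2}\rho^{-3},\qquad|F|_j=\sum_{l\leq j}\lambda^{-l}|\nabla^lF| .
\]
The last quantity is a pointwise norm. Constants may depend on $g,J,j$, but not on $\lambda$. We fix a cutoff $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{The beam}

\begin{lemm}\label{BEAM}
Near $\gamma$ there is a smooth $\Phi=\phi_0+i\psi=\Phi_2+O(|y|^3)$ with $\langle\nabla\Phi,\nabla\Phi\rangle=-1+O(|y|^\infty)$. There are also a real $E=\lambda^2+O(\lambda)$ and a function $a$, bounded in $C^\infty$ uniformly in $\lambda$, such that for all $m$,
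\[
|(\Delta+E)e^{\lambda\Phi+a}|_j\leq C_m(\lambda^{-J}+\lambda^2|y|^m)e^{\lambda\phi_0}.
\]
\end{lemm}

\begin{proof}
On Taylor series in $y$, the operator $\langle\nabla\Phi,\nabla\cdot\rangle$ equals $iD$ plus terms that raise the degree, where $D=\partial_s+\Gamma y\cdot\partial_y$. The linear forms $w=Y^{-1}y$ satisfy $Dw=0$, so $D(c(s)w^\nu)=c'(s)w^\nu$. The function $c(s)w^\nu$ is single valued when $c(s+\ell)=e^{i\nu\cdot\alpha}c(s)$. By \eqref{NONRES}, $D$ is invertible in each positive degree. This solves the eikonal equation to all orders, and Borel's lemma gives $\Phi$.

Now put $a=\sum_{k\leq J}\lambda^{-k}a_k$ and $E=\lambda^2+\sum_{k\leq J}\lambda^{1-k}E_k$. The equation at order $\lambda^{1-k}$ prescribes $2\langle\nabla\Phi,\nabla a_k\rangle+E_k$ in terms of earlier data. We solve it in degree zero by choosing the constant $E_k$, and in positive degrees by inverting $D$. This gives the estimate with a complex $E$. After a fixed cutoff we have an $L^2$ quasimode with relative error $O(\lambda^{-J})$. Self-adjointness gives $\Im E=O(\lambda^{-J})$, so we may replace $E$ by $\Re E$.
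\end{proof}

\subsection{Matching the weights to the beam}
The difference $\phi_i-\frac12\phi_0$ is $O(|y|^3)$. Multiplying it by a cutoff $\chi(|y|/r)$ preserves the bounds in Lemma \ref{NEAR}, uniformly in $r$. So we may assume that $\phi_i=\frac12\phi_0$ on a tube $\{\phi_0\geq-2\sigma\}$, with $\sigma$ small and fixed.

Choose a smooth convex function $G$ such that $G(x)=x+x^2$ near $[0,\infty)$, $G'=\frac12$ on $(-\infty,-\sigma/2]$, and $G''\geq2$ wherever $G'\geq\frac34$. On the tube, replace both weights by $G(\phi_0+\rho^2)-\rho^2$. Outside it, add the constant that makes them smooth. The new weights, still called $\phi_i$, are uniformly bounded in $C^\infty$. With
\[
t=-\rho^2-\phi_0,
\]
they satisfy
\begin{equation}\label{TANG}
\phi_1=\phi_2=\phi_0+t^2\qquad\text{on the tube }\{t\leq2\rho^2\}.
\end{equation}

Let $K_i'=K_i\setminus\{t<0\}$. We claim that at each $p\in K_i'$ there is a unit vector $e\perp\nabla\phi_i$ with
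\begin{equation}\label{GOOD}
|\nabla\phi_i|\geq c\rho,\qquad\bcal_{\phi_i}(e)\geq c\rho^4,\qquad|\nabla^2\phi_i(e,\cdot)|\leq C|\nabla\phi_i| .
\end{equation}
Outside $\{\phi_0\geq-\sigma\}$ this follows from compactness. Inside, we take for $e$ the normalized projection of $\nabla\psi$ to $\nabla\phi_0^\perp$. With $\beta=G'\in[\frac12,1]$, equations \eqref{EIK} give
\[
\bcal_{\phi_i}(e)=\frac{\beta(1-\beta^2)H}{1+|\nabla\phi_0|^2}+G''\beta^2|\nabla\phi_0|^4+O(|y|^\infty).
\]
The error is uniform in $\sigma$, so this is at least $c|y|^4$ if $\sigma$ is small. Since $|y|\geq c\rho$ on $K_i'$, the claim follows.

As $n\geq3$, there is a unit vector $v$ orthogonal to $e$ and $\nabla\phi_i(p)$. Put $d=9n$ and
\[
e_k=e\cos(k\rho^5)+v\sin(k\rho^5),\qquad\zeta_k=\nabla\phi_i(p)+i\sqrt{1+|\nabla\phi_i(p)|^2}\;e_k\qquad(1\leq k\leq d).
\]
Each $e_k$ satisfies \eqref{GOOD} with slightly different constants, and $\langle\zeta_k,\zeta_k\rangle=-1$. No continuity in $p$ is required of these choices.

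\subsection{Wave packets}

\begin{lemm}\label{PACKET}
For $p\in K_i'$ and $1\leq k\leq d$ there is a function
\[
P_{i,p,k}=\chi(|x|/R)\,e^{\lambda\Psi+b},
\]
written in normal coordinates $x$ at $p$, with the following properties. The functions $\Psi$ and $b$ are polynomials of bounded degree with bounded coefficients, and
\begin{equation}\label{REPSI}
\nabla\Psi(p)=\zeta_k,\qquad\Re\Psi=\phi_i-\tfrac12\eta|x|^2+O(|x|^3),\qquad c\rho^4\leq\eta\leq C.
\end{equation}
Moreover $|P_{i,p,k}|_j\leq Ce^{\lambda\phi_i}$ and $|(\Delta+E)P_{i,p,k}|_j\leq C\lambda^{-J}e^{\lambda\phi_i}$.
\end{lemm}

\begin{proof}
Write $\zeta_k=\xi+i\xi'$. Put $\eta=\bcal_{\phi_i}(e_k)/|\zeta_k|^2$ and $S=\nabla^2\phi_i(p)-\eta I$. Then $S(\xi,\xi)+S(\xi',\xi')=0$. This is the compatibility condition for a real symmetric matrix $T$ with
\[
T\xi=-S\xi',\qquad T\xi'=S\xi .
\]
We can take $T$ bounded, because $\xi\perp\xi'$, $|\xi'|\geq1$, and $|S\xi'|\leq C|\xi|$ by \eqref{GOOD}. Since $(S+iT)\zeta_k=0$, the polynomial
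\[
\phi_i(p)+\langle\zeta_k,x\rangle+\tfrac12\langle(S+iT)x,x\rangle
\]
solves $\langle\nabla\Psi,\nabla\Psi\rangle=-1$ up to $O(|x|^2)$.

The operator $\zeta_k\cdot\partial_x$ maps homogeneous polynomials of degree $m+1$ onto those of degree $m$, with a bounded right inverse. We can therefore solve the eikonal equation, and the transport equations for $b=\sum_{l\leq J}\lambda^{-l}b_l$, to any fixed order at $p$. In the latter, $(E-\lambda^2)/\lambda$ enters as a bounded parameter. Since $R\leq\lambda^{-1/3}$, a sufficiently high order makes the relative error $O(\lambda^{-J})$ on $|x|\leq2R$.

On that ball $\Re\Psi\leq\phi_i-c\rho^4|x|^2$, as $R\ll\rho^4$. The terms containing derivatives of the cutoff thus carry a factor $\exp(-c\rho^{-2})=O(\lambda^{-\infty})$.
\end{proof}

\section{The global quasimode}

\subsection{Definition and upper bounds}
Set
\[
U=\chi(t/\rho^2)\,e^{\rho^{-6}+\lambda\Phi+a},\qquad W_0=e^{\rho^{-6}+\lambda\phi_0},\qquad W_1=e^{\lambda\max(\phi_1,\phi_2)},
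\]
with $U$ extended by zero. By \eqref{TANG}, on the support of $U$,
\begin{equation}\label{RATIO}
W_0/W_1=\exp(\rho^{-6}-\lambda t^2).
\end{equation}
Let $0<t_1<t_2$ be the values of $t$ at which this ratio is $\rho^{-5n}$ and $\rho^{-4n}$. Both are $(1-o(1))R$. We divide $M$ into the \emph{core} $\ccal=\{t\leq t_1\}$ and the \emph{exterior} $\ecal=M\setminus\ccal$, and we put $W=W_0$ on $\ccal$ and $W=W_1$ on $\ecal$.

Let $\theta=\lambda\psi+\Im a$ be the argument of $U$. Then $(\theta/\lambda,y)$ are coordinates near $\gamma$, with uniformly bounded derivatives. In them, $\phi_0$ has a nondegenerate maximum at $y=0$ in each slice $\{\theta=\text{const}\}$. So $t$ increases strictly along the rays issuing from $y=0$ in a slice. We call these \emph{radial paths}.

Choose points $q$ on $\{t=t_2\}$, at mutual distances at least $5R$, whose coordinates $\theta/\lambda$ are equally spaced in $\R/\ell\Z$ with spacing between $\frac12\lambda^{-1/2}$ and $\lambda^{-1/2}$. They can be chosen one at a time. Indeed, each slice meets $\{t=t_2\}$ in a connected set of diameter at least $c\rho$, only $O(\rho^{-3})$ earlier points lie within $5R$ of that slice, and $\rho^{-3}R\ll\rho$. Put $Z_q=\rho^{-4n}P_{1,q,1}$. These functions have disjoint supports.

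Finally, let $p$ run over a maximal $\lambda^{-1/2}$-separated subset of $K_i'$, and define
\begin{equation}\label{UDEF}
u=\Re\Big(U+\sum_qZ_q+\sum_{i,p,k}c_{i,p,k}P_{i,p,k}\Big),\qquad|c_{i,p,k}|\leq1 .
\end{equation}
At each point the last sum has $O(\rho^{-3n})$ nonzero terms. So in the norms $|\cdot|_j$ the last sum is $O(\rho^{-3n}W_1)$, and the middle sum is $O(\rho^{-4n}W_1)$. Both vanish where $t<-C\rho R$. It follows from \eqref{RATIO} that
\begin{equation}\label{COREEST}
|u-\Re U|_j\leq C\rho^nW_0\qquad\text{on }\ccal .
\end{equation}
Put $f=(\Delta+E)u$. Where the cutoff in $U$ varies, $W_0/W_1=O(\lambda^{-\infty})$. Lemmas \ref{BEAM} and \ref{PACKET} therefore give $|f|_j\leq C\lambda^{-J}W_0$ on $\ccal$, and
\begin{equation}\label{EXTEST}
|u|_j\leq C\rho^{-5n}W_1,\qquad|f|_j\leq C\lambda^{1-J}W_1\qquad\text{within }\lambda^{-1}\text{ of }\ecal .
\end{equation}
This proves \eqref{Q1}. Also, \eqref{COREEST} gives
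\begin{equation}\label{PLANE}
u=|U|\big(\cos\theta+O(\rho)\big),\qquad\lambda^{-1}\nabla u=|U|\big(-\sin\theta\,\nabla\psi+O(\rho)\big)\qquad\text{on }\ccal,
\end{equation}
which proves \eqref{Q2} on $\ccal$.

\subsection{Choice of the coefficients}

\begin{lemm}\label{JETS}
The coefficients in \eqref{UDEF} can be chosen so that, everywhere on $\ecal$,
\[
|u|_1\geq\lambda^{-4n}W\qquad\text{and}\qquad|u|_{2d-1}\geq\lambda^{-1/8}W .
\]
\end{lemm}

\begin{proof}
Take the coefficients independent and uniform in the unit disc. Fix $x\in\ecal$ and an index $i$ with $W(x)=e^{\lambda\phi_i(x)}$. By Definition \ref{ADM}(iii) and the definition of $t_1$, the distance from $x$ to $M\setminus K_i'$ is much larger than $\lambda^{-1/2}$. By \eqref{REPSI}, $|P_{i,p,k}(x)|\asymp W(x)$ whenever $\operatorname{dist}(p,x)=O(\lambda^{-1/2})$.

\emph{The first jet.} Work in normal coordinates at $x$. Take centers $p_0,\dots,p_n$ within $\lambda^{-1/2}$ of the vertices of a regular simplex centered at $0$, whose size is a large constant times $\lambda^{-1/2}$. For $P_l=P_{i,p_l,1}$, \eqref{REPSI} gives
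\[
\lambda^{-1}\nabla\log|P_l|(x)=\nabla\phi_i(x)+\eta_lp_l+O(\lambda^{-1}).
\]
The simplex with vertices $\eta_lp_l$ contains the origin and has volume at least $c\rho^{4n}\lambda^{-n/2}$. The errors change its volume by $O(\lambda^{-(n+1)/2})$.

Vary the coefficient of each $P_l$ in the direction $\overline{P_l(x)}/|P_l(x)|$. The map from these $n+1$ real variables to $(u,\lambda^{-1}\nabla u)(x)/W(x)$ is affine, with determinant at least $\lambda^{-n}$ in modulus. By Fubini's theorem,
\begin{equation}\label{PROB1}
\mathbb P\big(|u|_1(x)\leq2\epsilon W(x)\big)\leq C\lambda^n\epsilon^{n+1}.
\end{equation}

\emph{The higher jet.} Take one center $p$ within $\lambda^{-1/2}$ of $x$, with its vector $v$. In normal coordinates at $p$,
\[
\lambda^{-j}\partial_v^jP_{i,p,k}(x)=\big(z_k^j+O(\lambda^{-1/2})\big)P_{i,p,k}(x),\qquad z_k=\langle\zeta_k,v\rangle .
\]
The $2d$ numbers $z_k,\overline{z_k}$ are $c\rho^5$-separated. Consider the real affine map from $(c_{i,p,k})_{k\leq d}$ to $\big(\lambda^{-j}\partial_v^ju(x)/W(x)\big)_{0\leq j<2d}$. By the Vandermonde formula, its determinant has modulus at least $c\rho^{10d^2}-C\lambda^{-1/2}\geq\lambda^{-1/10}$. Hence
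\begin{equation}\label{PROB2}
\mathbb P\big(|u|_{2d-1}(x)\leq2\lambda^{-1/8}W(x)\big)\leq C\lambda^{1/10-9n/4}.
\end{equation}

Apply \eqref{PROB1} with $\epsilon=\lambda^{-4n}$ on an $\epsilon\lambda^{-2}$-net of $\ecal$, and \eqref{PROB2} on a $\lambda^{-2}$-net. The total probability of failure is $O(\lambda^{-n}+\lambda^{1/10-n/4})$, which is less than one. By \eqref{EXTEST}, the bounds pass from the nets to all of $\ecal$ at the cost of the factor $2$.
\end{proof}

We fix such coefficients. Then \eqref{Q2} holds on $M$, and in particular zero is a regular value of $u$.

\section{Nodal domains of the quasimode}

For $j\in\Z$, consider the slab
\[
\Pi_j=\{x\in\ccal:\ |\theta(x)-\pi j|\leq1\},
\]
where $\theta$ is taken modulo $\lambda\ell$. Radial paths retract $\Pi_j$ to an arc of $\gamma$, so it is connected. By \eqref{PLANE}, $(-1)^ju>0$ on $\Pi_j$.

\subsection{Every nodal domain reaches the geodesic}\label{MAXSECT}
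Define the first order operators
\[
L_i=\lambda^{-1}\langle\nabla\phi_i,\nabla\cdot\rangle-|\nabla\phi_i|^2 .
\]
Write $u=u^{(1)}+u^{(2)}$, where $u^{(2)}$ collects the packets with $i=2$. We claim that
\begin{equation}\label{LEAF}
|L_iu^{(i)}|_1\leq C\rho^{-5n}R\,W\qquad\text{on }\ecal .
\end{equation}
For a packet, $\langle\nabla\phi_i,\nabla\Psi\rangle-|\nabla\phi_i|^2$ vanishes at the center, and so is $O(R)$ on the support. The cutoff contributes $O(\lambda^{-1}R^{-1})$, which is smaller. For the beam, $\nabla\phi_1=(1-2t)\nabla\phi_0$, so \eqref{EIK} gives $|L_1U|_1\leq CtW_0$ on $\ecal$. By \eqref{RATIO}, $tW_0/W_1$ is decreasing for $t\geq t_1$, and so it is at most $\rho^{-5n}R$. This proves \eqref{LEAF}.

\begin{prop}\label{REACH}
Every nodal domain of $u$ contains one of the slabs $\Pi_j$.
\end{prop}

\begin{proof}
Let $\Omega$ be a nodal domain, say a positive one. Let $x_0$ be a point where $u$ attains its maximum $m$ over $\Omega$. If $x_0\in\ccal$, then $\sin\theta(x_0)=O(\rho)$ by \eqref{PLANE}, so $x_0$ lies in a slab and we are done. Suppose that $x_0\in\ecal$. We first show that
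\begin{equation}\label{LOWMAX}
m\leq\lambda^{-0.49}W(x_0).
\end{equation}

If $x_0\notin X$, then $L_1=L_2$ near $x_0$. Since $\nabla u(x_0)=0$, we have $|L_1u(x_0)|=|\nabla\phi_1|^2m\geq c\rho^2m$, and \eqref{LEAF} gives \eqref{LOWMAX}. If $x_0\notin K_2$, the same argument applies, because $|u^{(2)}|_1(x_0)\leq e^{-c\lambda}W(x_0)$. The case $x_0\notin K_1$ is symmetric.

There remains the case $x_0\in X\cap K_1\cap K_2$. We have $|[L_1,L_2]F|\leq C\lambda^{-1}|F|_1$, so \eqref{LEAF} gives $|L_1L_2u|\leq C\rho^{-5n}RW$. By \eqref{Q2} and \eqref{EXTEST}, $|f|\leq m$ within $\lambda^{-1}$ of $x_0$. The Hessian of $u$ at $x_0$ is negative semidefinite with trace $f-Em$, so its operator norm is at most $2\lambda^2m$. With $\beta=|\nabla\phi_1||\nabla\phi_2|>4$,
\[
L_1L_2u(x_0)=\lambda^{-2}\nabla^2u(\nabla\phi_1,\nabla\phi_2)+\big(\beta^2+O(\lambda^{-1})\big)m\geq(\beta^2-2\beta-1)m\geq m .
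\]
Thus \eqref{LOWMAX} holds in every case.

Next let $r=\lambda^{-1/(8d)}$, and let $B$ be the ball of radius $r/\lambda$ about $x_0$. The function $w=u\mathbf 1_\Omega$ satisfies $0\leq w\leq m=w(x_0)$, and $\Delta w\geq-2\lambda^2m$ weakly on $B$. The local maximum principle \cite[Theorem 8.17]{GT} gives
\[
m\leq Cm\big(|\Omega\cap B|/|B|\big)^{1/2}+Cr^2m .
\]
So $\Omega$ fills at least a fixed proportion of $B$.

Let $P$ be the Taylor polynomial of degree $4d-1$ of $x\mapsto u(\exp_{x_0}(x/\lambda))/W(x_0)$. By \eqref{EXTEST} and \eqref{LOWMAX},
\[
|P|\leq\lambda^{-0.49}+C\rho^{-5n}r^{4d}\leq2\lambda^{-0.49}
\]
on a fixed proportion of the ball of radius $r$. By the Remez inequality for polynomials of bounded degree, $|P|\leq C\lambda^{-0.49}$ on the whole ball. Hence
\[
|u|_{2d-1}(x_0)\leq C\lambda^{-0.49}r^{-2d}\,W(x_0)=C\lambda^{-0.24}W(x_0).
\]
This contradicts Lemma \ref{JETS}.
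\end{proof}

\subsection{Joining the slabs by helicoids}\label{HELSECT}

\begin{prop}\label{JOIN}
For every $j$, the slabs $\Pi_j$ and $\Pi_{j+2}$ lie in the same nodal domain.
\end{prop}

\begin{proof}
Choose $q$ with $|\theta(q)-\pi j|\leq\lambda^{1/2}$, and let $B$ be the ball of radius $3\lambda^{-1/2}$ about $q$. On $B$ write $Z_q=|Z_q|e^{i\theta'}$ and $\tau=\log|Z_q/U|$. There $|Z_q|\asymp\rho^{-4n}W_1$, and the other $Z_{q'}$ vanish. So
\begin{equation}\label{TWOWAVE}
u=|Z_q|\big(e^{-\tau}\cos\theta+\cos\theta'+O(\rho^n)\big)\qquad\text{on }B .
\end{equation}
The choice of $t_2$ gives $\tau(q)=O(1)$. In normal coordinates at $q$, up to errors $O(\lambda^{1/2})$ on $B$,
\[
\nabla\tau=-2\lambda t_2\nabla\phi_0(q),\qquad\nabla\theta=\lambda|\nabla\psi(q)|\,e,\qquad\nabla\theta'=\lambda\sqrt{1+|\nabla\phi_1(q)|^2}\;e_1 .
\]
The first vector has length $\asymp\lambda^{1/2}\rho^{-2}$ and is orthogonal to the other two, which make an angle $\rho^5$. Hence $(\tau,\theta,\theta'):B\to\R^3$ is a submersion whose differential has a right inverse of norm $O(\lambda^{-1/2}\rho^2)$. Paths of bounded length in $\R^3$ therefore lift to paths of length $o(\lambda^{-1/2})$.

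Moving from $q$ by at most $2\lambda^{-1/2}$ in the direction $\pm e$, we reach a point where $\theta=\pi j$ and still $\tau=O(1)$. Fix a large constant $\tau_0$. By lifting a bounded path, we then reach a point with coordinates $(-\tau_0,\pi j,\pi k)$, for some $k\equiv j\pmod 2$. From there, lift the polygon
\[
(-\tau_0,\pi j,\pi k)\to(1,\pi j,\pi k)\to(1,\pi j+2\pi,\pi k)\to(-\tau_0,\pi j+2\pi,\pi k).
\]
By \eqref{TWOWAVE}, $(-1)^ju>0$ along this lift.

At its two endpoints, $W_0/W_1\geq ce^{\tau_0}\rho^{-4n}$, with $c$ independent of $\tau_0$. By \eqref{RATIO}, this persists along the radial paths from the endpoints to $\ccal$. For $\tau_0$ large we thus have $|u-\Re U|\leq\frac12|U|$ on those paths, while $\cos\theta=(-1)^j$. So $(-1)^ju>0$ on them too, and they end in $\Pi_j$ and $\Pi_{j+2}$.
\end{proof}

\begin{rema}
In this proof $U+Z_q=|U|\big(1+e^{\tau+i(\theta'-\theta)}\big)e^{i\theta}$. The middle factor has regular zeros at $\tau=0$, $\theta'-\theta\in\pi+2\pi\Z$. The polygon passes around one of them, and so climbs one turn of the helicoid of \cite{JZ}.
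\end{rema}

Propositions \ref{REACH} and \ref{JOIN} give $N(u)=2$. This proves Proposition \ref{QUASI}.

\section{Perturbation of the metric and genericity}\label{PERT}

In this section $n\geq2$.

\subsection{From quasimodes to eigenfunctions}

\begin{lemm}\label{EXACT}
Suppose $g$ has two-domain quasimodes. Then there are metrics arbitrarily close to $g$ having an eigenfunction of arbitrarily large eigenvalue, with zero as a regular value and with two nodal domains.
\end{lemm}

\begin{proof}
With $f=(\Delta+E)u$, put
\[
b=-\frac{f}{u^2+|\nabla u|^2},\qquad\sigma=1+bu .
\]
By \eqref{Q1} and \eqref{Q2}, the $C^k$ norms of $bu$ and $b\nabla u$ are $O(\lambda^{C_k-J})$, with $C_k$ independent of $J$; the powers of $W$ cancel at each point. Since $f+b|\nabla u|^2=-bu^2$,
\[
\dv(\sigma\nabla u)=-\big(E+bu-\dv(b\nabla u)\big)u .
\]
So $\tilde u=\sigma^{1/2}u$ solves $\Delta\tilde u+(E+V)\tilde u=0$, where
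\[
V=\frac{E+bu-\dv(b\nabla u)}{\sigma}-\frac{\Delta\sigma^{1/2}}{\sigma^{1/2}}-E .
\]
Given $k>n/2$, choose $J$ so large that $\|V\|_{H^k}\to0$ as $\lambda\to\infty$. If $n=2$, then $\tilde u$ is an eigenfunction of $(1+V/E)g$ with eigenvalue $E$.

If $n\geq3$, put $\nu=\frac{n+2}{n-2}$. Then $\tilde u/w$ is an eigenfunction of $w^{4/(n-2)}g$ with eigenvalue $E$, provided that $w>0$ and
\[
\Delta w+(E+V)w=Ew^\nu .
\]
For $w=1+h$, this equation reads
\[
h=\big((\nu-1)E-\Delta\big)^{-1}\Big(V(1+h)-E\big((1+h)^\nu-1-\nu h\big)\Big).
\]
The resolvent has norm $O(1/E)$ on the algebra $H^k$. The right side is therefore a contraction on a small ball, uniformly in $E$. Its fixed point satisfies $\|h\|_{H^k}\leq C\|V\|_{H^k}$, and is smooth by elliptic regularity.

In both cases the eigenfunction is $u$ times a smooth positive function. Since $k$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Splitting the eigenvalue}

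\begin{lemm}\label{SIMPLE}
In Lemma \ref{EXACT} the eigenvalue may be taken to be simple.
\end{lemm}

\begin{proof}
Let $g,u,E$ now denote the metric, eigenfunction and eigenvalue given by that lemma. On the eigenspace, consider the quadratic form $B_0(v)=\int_{\{u=0\}}v^2$. If $B_0(v)=0$, then $v$ solves the Dirichlet problem on a nodal domain of $u$, where $E$ is the lowest eigenvalue. So $v$ is a multiple of $u$ there, and everywhere by unique continuation. Thus $u$ spans the kernel of $B_0$.

For the family $e^{\epsilon h}g$, the first variation of the eigenvalue is given by the form
\[
B(v)=\int_Mh\Big(\frac{n-2}2|\nabla v|^2-\frac n2Ev^2\Big)=\int_Mv^2\Big(\frac{n-2}4\Delta-E\Big)h .
\]
The operator acting on $h$ is invertible, so a suitable smooth $h$ makes $B$ as close to $B_0$ as we wish. The lowest eigenvalue of $B$ is then simple, with an eigenvector close to $u$. By analytic perturbation theory, for small $\epsilon\neq0$ the metric $e^{\epsilon h}g$ has a simple eigenvalue near $E$ whose eigenfunction is $C^1$-close to $u$. Zero remains a regular value and the nodal sets are isotopic.
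\end{proof}

\begin{proof}[Proof of Proposition \ref{GENERIC} and Theorem \ref{MAIN}(2)]
Let $\mathcal O_k$ consist of the metrics in the given open set with a simple eigenvalue larger than $k$ whose eigenfunction has zero as a regular value and two nodal domains. This set is open, because such an eigenfunction varies continuously in $C^1$. It is dense by Lemmas \ref{EXACT} and \ref{SIMPLE}. Metrics with simple spectrum are residual by Uhlenbeck's theorem \cite{Uh}. Intersecting that set with all the $\mathcal O_k$ proves Proposition \ref{GENERIC}. Together with Proposition \ref{QUASI}, it gives Theorem \ref{MAIN}(2).
\end{proof}

\section{Spaces of constant curvature}

We now prove Theorem \ref{CONST}.

\subsection{Flat tori}
We use the smooth KAM theorem \cite{Sa} in the following form. For every $g$ close enough to a given flat metric on $\T^n$, there is a smooth closed $1$-form $\omega$ with $|\omega|_g=1$ whose dual vector field $\omega^\sharp$ is smoothly conjugate to a constant Diophantine field. In particular, every smooth function can be written as $\omega^\sharp a$ plus a constant, with $a$ smooth and with a finite loss of derivatives.

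There are infinitely many primitive classes $\kappa\in H^1(\T^n;\Z)$ with $2\pi\kappa=\lambda[\omega]+O(1)$ and $\lambda\to\infty$. If the line through $[\omega]$ is irrational, this follows from Dirichlet's approximation theorem. If it is spanned by a primitive class $\kappa_0$, use $m\kappa_0+\kappa_1$, where $\kappa_0,\kappa_1$ are part of a basis.

Let $\eta$ be the constant form representing $2\pi\kappa-\lambda[\omega]$, and put
\[
U=\exp\Big(i\int(\lambda\omega+\eta)+\sum_{k\leq J}\lambda^{-k}a_k\Big),\qquad E=\lambda^2+\sum_{k\leq J}\lambda^{1-k}E_k .
\]
The equation $(\Delta+E)U=0$ at order $\lambda^{1-k}$ prescribes $2i\omega^\sharp a_k+E_k$ in terms of earlier data. So it can be solved, with bounds uniform in $\eta$. As in Lemma \ref{BEAM}, we may replace $E$ by its real part.

Since $|U|\asymp1$ and $d\arg U=\lambda\omega+O(1)$, the function $u=\Re U$ satisfies \eqref{Q1} and \eqref{Q2} with $W=1$. The map $\arg U:\T^n\to S^1$ is a fibration in a primitive class, so its fibers are connected and $N(u)=2$. Proposition \ref{GENERIC} now applies.

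\subsection{The round sphere}
Write the round metric as $\cos^2r\,ds^2+dr^2+\sin^2r\,d\omega^2$. Let $z=e^{is}\cos r$, which is the restriction of a complex linear coordinate, and put $\phi_1=|z|^{1/2}-1$.

The inequality $F'<-A'/A$ in \eqref{RADIAL} says that $A^2(1+\phi_1'^2)$ has negative derivative in $r$. Here
\[
A^2(1+\phi_1'^2)=|z|^2+\tfrac14\big(|z|-|z|^3\big),
\]
which has positive derivative in $|z|$. So $\phi_1$ is admissible for $0<|z|<1$.

Next consider $|z-\epsilon|^{1/2}$. The real components of $z$ satisfy $\langle\nabla z_a,\nabla z_b\rangle=\delta_{ab}-z_az_b$ and $\nabla^2z_a=-z_ag$. Taking $e$ in the span of their gradients, we get
\[
\bcal_{|z-\epsilon|^{1/2}}(e)=\tfrac1{16}|z-\epsilon|^{-5/2}\big(1+O(|z|+\epsilon)\big).
\]
Fix a small $r_1$, then $0<\epsilon\ll r_1$, and set
\begin{gather*}
\phi_2=\big|z-\epsilon\chi(|z|/r_1)\big|^{1/2}-1,\qquad X=\{|z|\leq2r_1\},\\
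K_1=\{|z|\geq\epsilon/4\},\qquad K_2=\{|z-\epsilon|\geq\epsilon/4\}.
\end{gather*}
Where the cutoff varies, $\phi_2$ is $C^2$-close to $\phi_1$. After smoothing each $\phi_i$ outside $K_i$, conditions (ii)--(iv) of Definition \ref{ADM} therefore hold, with $\gamma=\{r=0\}$.

This great circle is not stable. Make a $C^\infty$-small change of $A=\cos r$ near $r=0$ so that the Jacobi equation becomes $Y''=-\kappa^2Y$, with $\kappa$ slightly larger than $1$. Then $\gamma$ is stable and $Q=\kappa r^2/2$. Since $\phi_1=-r^2/4+O(r^4)$, the adjustment of the weights in the first paragraph of Section \ref{OPEN} shows that the new metric is admissible. This completes the proof of Theorem \ref{CONST}.

\begin{thebibliography}{CJLS}

\bibitem[Bu]{Bu} N. Burq, \emph{D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel}, Acta Math. 180 (1998), 1--29.

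\bibitem[CJLS]{CJLS} D. Cianci, C. Judge, S. Lin and C. Sutton, \emph{Spectral multiplicity and nodal sets for generic torus-invariant metrics}, arXiv:2207.14405.

\bibitem[EP]{EP} A. Enciso and D. Peralta-Salas, \emph{Eigenfunctions with prescribed nodal sets}, arXiv:1404.1039.

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem[GY]{GY} P. Gu and S.-T. Yau, \emph{Many critical points for eigenfunctions on closed surfaces}, arXiv:2612.03571.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{Differential equations without solutions}, Math. Ann. 140 (1960), 169--173.

\bibitem[JN]{JN} D. Jakobson and N. Nadirashvili, \emph{Eigenfunctions with few critical points}, J. Differential Geom. 53 (1999), 177--182.

\bibitem[JZ16]{JZ16} J. Jung and S. Zelditch, \emph{Number of nodal domains and singular points of eigenfunctions of negatively curved surfaces with an isometric involution}, J. Differential Geom. 102 (2016), 37--66.

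\bibitem[JZ]{JZ} J. Jung and S. Zelditch, \emph{Boundedness of the number of nodal domains for eigenfunctions of generic Kaluza-Klein 3-folds}, arXiv:1806.04712.

\bibitem[KT]{KT} W. Klingenberg and F. Takens, \emph{Generic properties of geodesic flows}, Math. Ann. 197 (1972), 323--334.

\bibitem[Le]{Le} H. Lewy, \emph{On the minimum number of domains in which the nodal lines of spherical harmonics divide the sphere}, Comm. Partial Differential Equations 2 (1977), 1233--1244.

\bibitem[Mi]{Mi} J. Milnor, \emph{Lectures on the h-cobordism theorem}, Princeton University Press, 1965.

\bibitem[OAI]{OAI} OpenAI, \emph{Smooth counterexamples to Yau's nodal upper bound in dimensions three and four}, preprint, 2026, github.com/openai/math.

\bibitem[Pl]{Pl} A. Pli\'s, \emph{On non-uniqueness in Cauchy problem for an elliptic second order differential equation}, Bull. Acad. Polon. Sci. 11 (1963), 95--100.

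\bibitem[Ra]{Ra} J. Ralston, \emph{On the construction of quasimodes associated with stable periodic orbits}, Comm. Math. Phys. 51 (1976), 219--242.

\bibitem[Sa]{Sa} D. Salamon, \emph{The Kolmogorov--Arnold--Moser theorem}, Math. Phys. Electron. J. 10 (2004), Paper 3.

\bibitem[St]{St} A. Stern, \emph{Bemerkungen \"uber asymptotisches Verhalten von Eigenwerten und Eigenfunktionen}, Dissertation, G\"ottingen, 1925.

\bibitem[Uh]{Uh} K. Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. 98 (1976), 1059--1078.

\end{thebibliography}

\end{document}
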